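# Regularity for weak Einstein metrics with square integrable connection

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider bounded, uniformly positive Riemannian metrics of class $W^{1,2}$ that solve the Einstein equation in the sense of distributions. On a closed $n$-manifold, every such metric is real analytic in harmonic coordinates outside a closed set of dimension at most $n-5$. There are no singularities if $n\le4$, and none in any dimension if the metric is continuous or has vanishing mean oscillation. The nonlinearity is only integrable, and its worst part has no div-curl structure. We show that it cannot concentrate in codimension two, using a Gauss–Bonnet type identity and a weighted Hardy space estimate.

**Contents.** 1 Introduction · 2 Notation · 3 Weak Einstein metrics and their harmonic functions · 4 Harmonic charts at all scales · 5 The linearized equations · 6 Regularity · 7 Conclusion and open problems · References · Appendix

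## 1 Introduction

### 1.1 Analytic background and statement of the problem

We study weak solutions of
$$\operatorname{Ric}(g)=\lambda g,\qquad\lambda\in\mathbb R,\tag{1.1}$$
in dimension $n\ge3$. In local coordinates, the unknown metric is only assumed to satisfy
$$g\in W^{1,2},\qquad \Lambda^{-1}I\le g\le\Lambda I.\tag{1.2}$$
This is the class of Geroch and Traschen [GT]. The Christoffel symbols are in $L^2$, which is just enough to define the curvature as a distribution. It is also the energy class of the first order Einstein–Hilbert action. Pulling back a smooth solution by a bi-Lipschitz $W^{2,2}$ map gives a weak solution, so the question is whether $g$ is smooth in *some* coordinates.

We prove that it is, provided that $g$ has small mean oscillation (Theorem 6.1). Without that assumption, on a closed manifold, it is smooth outside a closed set of codimension at least five (Theorem 6.2). Singular sets of codimension six occur.

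Harmonic maps offer a comparison. In higher dimensions, weakly harmonic maps may be nowhere continuous [R]. The partial regularity theorems of Evans [Ev], Bethuel [Be] and Rivière–Struwe [RS] require stationarity, and they use that the quadratic term lies in the Hardy space after a change of frame. For (1.1), no stationarity assumption is needed, but the Hardy space argument is not sufficient.

To see the difficulty, let $u^1,\dots,u^n$ be harmonic functions with Hessians $H^a$. Their Gram matrix $G$ solves $\Delta G^{ab}=2\langle H^a,H^b\rangle+2\lambda G^{ab}$. The quadratic term is nonnegative and only in $L^1$, and $G$ may degenerate even if $g$ is continuous. In a blow-up, the quadratic term leaves a matrix-valued measure $P$, which satisfies the stationarity equation of a generalized varifold of codimension two, as in [AmS, L].

Our main step shows that the density of $P$ has three eigenvalues bounded away from zero. We obtain this from an integral identity along the level surfaces of $n-2$ of the functions. Its terms carry a degenerate weight. We control them through products of a gradient, a divergence-free field and a bounded factor, which are estimated by the theorem of Coifman, Lions, Meyer and Semmes [CLMS], as in [RS, GN]. The eigenvalue bound makes a cubic sum of oscillations decay over the scales. This forces $P=0$, and Hölder continuity follows.

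### 1.2 Geometric background and earlier results

DeTurck and Kazdan [DK] proved that classical Einstein metrics are analytic in harmonic coordinates. Taylor [T] extended the method to $W^{1,2}$ metrics with a Hölder or Dini type modulus of continuity. Related theories cover $W^{2,p}$ metrics with $p>n/2$ [ACR] and curvature in the Lorentz space $L^{n/2,1}$ [MaR]. In these settings the hypotheses guarantee that harmonic coordinates exist. For us their existence is part of the conclusion.

For metrics in $L^\infty\cap W^{1,n}$, Lee, Litzinger and Simon [LLS] prove rigidity on tori and in the positive mass theorem. Mondino and Ryborz [MoR] show that distributional and synthetic lower Ricci bounds agree for continuous $W^{1,2}$ metrics.

The closest results are those of Antonelli and Székelyhidi [AS]. They assume that a bounded metric is already smooth and Einstein outside a closed set. They remove that set if the metric is continuous and the Assouad codimension exceeds $2$, or if $n=4$ and it exceeds $8/3$. We assume (1.2) and the weak equation, but no smoothness anywhere. As far as we know, regularity in this class was open even for continuous metrics, and even almost everywhere.

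Section 3 derives the equations for harmonic functions, and Section 4 constructs charts. Section 5 contains the analysis of $P$. The main theorems are stated and proved in Section 6. The Appendix proves that harmonic functions are Lipschitz.

## 2 Notation

All metrics satisfy (1.2), and constants $C$ depend only on $n$ and $\Lambda$ unless stated otherwise. The symbols $\nabla$, $\operatorname{div}$, $\Delta$, $\langle\cdot,\cdot\rangle$, $dV$ and the word *harmonic* refer to $g$. Harmonic functions belong to $W^{1,2}$. The Euclidean derivative and Laplacian are $D$ and $\Delta_0$.

Balls $B=B_r(x)$ are Euclidean, $tB=B_{tr}(x)$, and $f_B=\operatorname{avg}_Bf$ is the Lebesgue mean. Rescaling $B_r(x)$ to $B_1$ replaces $\lambda$ by $r^2\lambda$ and a function $v$ by $r^{-1}v(x+r\,\cdot)$. We write $\mathcal A$ for the algebra $W^{1,2}_{\rm loc}\cap L^\infty_{\rm loc}$, and we fix exponents $1<q_1<q<n/(n-1)$.

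Besides the De Giorgi–Nash–Moser estimates, we use a standard consequence of the Green function estimates in [LSW]. If $F\in W^{1,2}(B_1)$ and $\Delta F=\mu$ is a measure, then for $t<1$,
$$|\mu|(B_t)+\|DF\|_{L^q(B_t)}\le C_t\big(\|F\|_{L^1(B_1)}+\mu^-(B_1)\big).\tag{2.1}$$

## 3 Weak Einstein metrics and their harmonic functions

A *weak Einstein metric* is a distributional solution of (1.1) satisfying (1.2). Its Ricci tensor belongs to $W^{-1,2}+L^1$, so it can be tested with compactly supported elements of $\mathcal A$. By mollification, the Ricci identity gives
$$\int\big(\operatorname{div}X\operatorname{div}Y-\operatorname{tr}(\nabla X\circ\nabla Y)\big)\,dV=\lambda\int\langle X,Y\rangle\,dV\tag{3.1}$$
for vector fields $X,Y\in\mathcal A$ with $Y$ compactly supported. From now on, $g$ is a weak Einstein metric.

**Lemma 3.1.** *Let $\kappa\ge0$, let $\psi$ be Lipschitz, and let $f\in W^{1,2}$ solve $\Delta f=\kappa(f-\psi)$. Then $df\in\mathcal A$, and weakly*
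$$\tfrac12\Delta|df|^2=|\nabla df|^2+\langle d\Delta f,df\rangle+\lambda|df|^2.\tag{3.2}$$

The proof is in the Appendix.

Let $v=(v^a)$ be a tuple of at most $n$ harmonic functions. Put $G^{ab}=\langle dv^a,dv^b\rangle$ and $H^a=\nabla dv^a$. Then
$$\boxed{\ \Delta G^{ab}=2\langle H^a,H^b\rangle+2\lambda G^{ab}.\ }\tag{3.3}$$
If $B$ has radius $r$ and $|\lambda|r^2\le1$, Moser's estimate for linear combinations of the $v^a$ gives the matrix inequality
$$G\le C_t\,G_B\quad\text{on }tB,\qquad t<1.\tag{3.4}$$
If $|\lambda|\le1$ and $\operatorname{avg}_{B_1}|G-I|\le1$, we apply (2.1) first to $\operatorname{tr}(G-I)$ and then to each entry. This gives
$$\int_{B_t}|H|^2+\|DG\|_{L^q(B_t)}\le C_t\Big(\int_{B_1}|G-I|+|\lambda|\Big).\tag{3.5}$$

At a point where $G>0$, multiply $v$ by a constant matrix so that the gradients $e_a=\nabla v^a$ are orthonormal there. Complete them by vectors $e_\mu$ to an orthonormal basis $(e_i)$, and let $\Gamma^a_{ij}$ be the components of the new Hessians. We set
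$$|H|_G^2=\sum(\Gamma^a_{ij})^2,\quad R=\sum(\Gamma^a_{\mu i})^2,\quad t_i=\sum_a\Gamma^a_{ai},\quad N_i=t_i^2-\sum_{a,b}\Gamma^a_{bi}\Gamma^b_{ai}.$$
For $w=\sqrt{\det G}$, the chain rule and (3.3) formally give
$$dw(e_i)=wt_i,\qquad \Delta w=w\Big(R+\sum_iN_i+\ell\lambda\Big),$$
where $\ell$ is the number of components of $v$.

Suppose $G\le CI$. In a basis diagonalizing $G$, the terms with $a=b$ cancel in $N_i$. Hence $w|N_i|\le C|H|^2$, and also $|dw|\le C|H|$. The chain rule is legitimate for $\Xi(w)$ when $\Xi$ is smooth, convex and zero near $0$. Letting $\Xi'\uparrow1$ on $(0,\infty)$, we obtain $w\in\mathcal A$ and
$$\Delta w\ge wR-C(|H|^2+|\lambda|)\tag{3.6}$$
weakly, with $wR=0$ on $\{w=0\}$.

For $\ell=n$ we also use Koszul's formula
$$2H^a(\nabla v^b,\nabla v^c)=\langle dG^{ab},dv^c\rangle+\langle dG^{ac},dv^b\rangle-\langle dG^{bc},dv^a\rangle.\tag{3.7}$$
It implies $|H|_G\le C|G^{-1}||DG|$.

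## 4 Harmonic charts at all scales

A *$\delta$-chart* on a ball $B$ of radius $r$ is a harmonic map $v:B\to\mathbb R^n$ with
$$\operatorname{avg}_B|G-I|\le\delta,\qquad |v(x)-v(x')|\ge\Lambda^{-1/2}|x-x'|-\delta r\quad(x,x'\in B).$$
It need not be injective. For any harmonic tuple with $G_B>0$, define
$$v^B=G_B^{-1/2}v,\qquad a_v(B)=\operatorname{avg}_B\big|G_B^{-1/2}GG_B^{-1/2}-I\big|.$$
The number $a_v(B)$ is unchanged when $v$ is multiplied by an invertible matrix. It does not increase when components are omitted.

**Lemma 4.1.** *Let $v_j$ be $\delta_j$-charts on $B_1$ for weak Einstein metrics $g_j$, with $|\lambda_j|\le1$, $\delta_j\to0$ and $v_j(0)=0$. A subsequence converges uniformly on $B_{3/4}$ to a $C$-bi-Lipschitz map $\varphi$. With $\Omega=\varphi(B_{1/4})$, there is $c_0\in[1/C,C]$ such that*
$$\int_{B_{1/4}}f_j\,\psi(v_j)\,dV_j\to c_0\int_\Omega(f\circ\varphi^{-1})\,\psi\,dy\tag{4.1}$$
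*whenever $\psi\in C_c(\Omega)$ and $f_j\to f$ in $L^1$.*

*Proof.* The first assertion follows from (3.4). Let $m$ be a weak$^*$ limit of $\sqrt{\det g_j}$. For $\psi\in C_c^\infty(\Omega)$ and large $j$, the function $\psi(v_j)$ has compact support in $B_{1/4}$. Testing $\Delta v^a_j=0$ with it and passing to the limit gives $\int(\partial_a\psi)(\varphi)\,m\,dx=0$. Thus $\varphi_*(m\,dx)=c_0\,dy$ on $\Omega$. ∎

The next lemma is a version of the transformation theorems in [CN, CJN].

**Lemma 4.2.** *There is $\tau_0>0$ such that for every $\varepsilon>0$ the following holds with some $\delta>0$. Suppose that $|\lambda|\le1$ and that every ball $B\subset B_1$ carries a $\delta$-chart. Let $u$ be the chart of $B_1$. Then $u^B$ is an $\varepsilon$-chart on $B=B_r(x)$ whenever $|x|<1/2$ and $r\le\tau_0/2$.*

*Proof.* We may take $\varepsilon$ small. By induction and rescaling, it suffices to prove one step: if $B_1$ carries a $\delta$-chart, and $u$ is a harmonic $n$-tuple with $G_{B_1}=I$ and $a_u(B_1)\le\varepsilon$, then $u^{B_t}$ is an $\varepsilon$-chart on $B_t$ for $\tau_0^2\le t\le\tau_0$.

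Consider a sequence $u_j$ of such tuples, with $u_j(0)=0$, and charts $v_j$ as in Lemma 4.1. A subsequence of $u_j$ converges uniformly on $B_{1/4}$ to some $U\circ\varphi$. Since $\Delta\psi(v_j)=G_{v_j}:D^2\psi(v_j)$, formula (4.1) gives $\Delta_0U=0$.

On $B_{1/5}$, the difference $u_j-U(v_j)$ tends to zero uniformly, and its Laplacian tends to zero in $L^1$. It therefore tends to zero in $W^{1,2}(B_{1/6})$. Hence $G_{u_j}\to Q\circ\varphi$ in $L^1(B_{1/6})$, where $Q=DU\,DU^T$. In particular, $\|Q-I\|_{L^1}\le C\varepsilon$ on $\varphi(B_{1/6})$.

Now use $\Delta_0Q^{ab}=2D^2U^a:D^2U^b$ on successively smaller balls about $0$, of radius at least $1/C$. We first obtain $|D^2U|^2\le C\varepsilon$. Then $|Q-I|+|DQ|\le C\varepsilon$, and finally $|D^2U|\le C\varepsilon$ by (3.7). Thus $DU$ oscillates by at most $Ct\varepsilon$ on $\varphi(B_t)$. For small $\tau_0$, both chart conditions hold in the limit with $\varepsilon/2$. They therefore hold with $\varepsilon$ for large $j$. ∎

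**Lemma 4.3.** *Let $v$ be a harmonic tuple with $G_{B_1}=I$ and $a_v(B)\le\varepsilon$ for all $B\subset B_1$. Given $p<\infty$, if $\varepsilon$ is small enough, then $\int_{B_{1/2}}|G^{-1}|^p\le C_p$. If $F$ is smooth and compactly supported in the positive definite matrices, then*
$$[F(TGT^T)]_{{\rm BMO}(B_{1/2})}\le C_F\sqrt\varepsilon\qquad\text{for every invertible }T.$$

*Proof.* The distance $\operatorname{dist}(G,G')=\inf\{t:e^{-t}G\le G'\le e^tG\}$ is invariant under $G\mapsto TGT^T$. By Chebyshev's inequality, $\operatorname{dist}(G,G_B)\le2\sqrt\varepsilon$ outside a fraction $\sqrt\varepsilon$ of each ball $B$.

The John–Strömberg theorem [Str] says that a function which is within $t$ of a constant on three quarters of each cube has BMO seminorm at most $Ct$. Apply it to $F(TGT^T)$ and to $\min(\operatorname{dist}(G,I),L)$. For the latter function, use the John–Nirenberg inequality and let $L\to\infty$. ∎

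## 5 The linearized equations

In this section we assume, with $\varepsilon$ small:

**(A$_\varepsilon$)** The map $u:B_1\to\mathbb R^n$ is harmonic, $G_{B_1}=I$, $|\lambda|\le\varepsilon^2$, and $u^B$ is an $\varepsilon$-chart on every ball $B\subset B_1$.

After rescaling and normalization, this assumption passes to all smaller balls. Define
$$E(B_r(x))=a_u(B_r(x))+|\lambda|^{1/2}r,\qquad E=E(B_1),\qquad h=G-I.$$
By (3.4), (3.5), (3.7) and Lemma 4.3, on $B_{1/2}$ we have
$$|h|\le C,\qquad \|H\|_{L^2}^2+\|h\|_{W^{1,q}}+\big\||H|_G\big\|_{L^{q_1}}\le CE,\qquad \|h\|_{L^2}^2\le CE^q.\tag{5.1}$$

Let $z=(u^3,\dots,u^n)$, with Gram matrix $\hat G$ and Hessians $\hat H$, and put $K=|\hat H|_{\hat G}$. The quantities $w,R,t_i,N_i,\Gamma^a_{ij}$ now refer to $z$. In Sections 5.1 and 5.2, $a,b,c\ge3$ and $\mu\in\{1,2\}$.

### 5.1 A weighted estimate by compensation

We use the following form of the estimate in [CLMS]. Let $f_1$ be bounded on a ball $B$. Let $f_2\in W^{1,2}$ and $Z\in L^2$ have compact support in $B$, with $\sum_i\partial_iZ^i=0$. Then
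$$\Big|\int f_1\,Df_2\cdot Z\,dx\Big|\le C[f_1]_{{\rm BMO}(B)}\|Df_2\|_2\|Z\|_2 .$$
For a compactly supported 2-form $\beta\in\mathcal A$, the field
$$Z^j=\partial_i\big(\sqrt{\det g}\,\beta^{ij}\big)=\sqrt{\det g}\,\nabla_i\beta^{ij}$$
is divergence free. Hence, if also $f_1\in\mathcal A$, integration by parts gives
$$\Big|\int\langle df_1\wedge df_2,\beta\rangle\,dV\Big|\le C[f_1]_{{\rm BMO}(B)}\|df_2\|_2\|\nabla\beta\|_2.\tag{5.2}$$
Only the covariant derivative of $\beta$ appears, so no bound on $Dg$ is needed.

**Lemma 5.1.** *For Lipschitz $\zeta$ with compact support in $B_{1/2}$,*
$$\int\zeta^2wK^2\,dV\le-C_1\int\langle dw,d\zeta^2\rangle\,dV+C\int\zeta^2|\hat H|^2\,dV+C\|\zeta\|^2_{W^{1,\infty}}E^q.$$

*Proof.* Let $\hat G_{ab}$ denote the inverse matrix, and define
$$J=\sum\hat G_{aa'}\hat G_{bb'}\hat G_{cc'}\,\langle d\hat G^{bc}\wedge d\hat G^{ac'},\,dz^{a'}\wedge dz^{b'}\rangle.$$
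This expression is unchanged when $z$ is replaced by $Tz$. In a normalized frame, $d\hat G^{ab}(e_c)=\Gamma^a_{bc}+\Gamma^b_{ac}$. With $m_c=\sum_a\Gamma^c_{aa}$, expansion gives
$$J=\sum(\Gamma^a_{bc})^2+3\sum\Gamma^a_{bc}\Gamma^b_{ac}-\sum_c(t_c+m_c)^2.$$
Consequently,
$$J+3\sum_cN_c=\sum(\Gamma^a_{bc})^2+\sum_c\big(3t_c^2-(t_c+m_c)^2\big)\ge\sum(\Gamma^a_{bc})^2-2\sum_cm_c^2.$$
Harmonicity gives $m_c=-\Gamma^c_{11}-\Gamma^c_{22}$, so $\sum m_c^2\le2R$. Therefore
$$K^2\le J+3\sum_cN_c+6R.\tag{5.3}$$

Fix $\kappa>0$ and put $\rho(w)=w^2/(w+\kappa)$. The integral $I_\kappa=\int\zeta^2\rho(w)K^2dV$ is finite, because $wK\le C|\hat H|$. Let $\vartheta$ be a smooth cutoff, equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty)$. On $\{w\ge1/4\}$ we have $K\le C|\hat H|$. Thus (5.3) yields
$$I_\kappa\le\int\zeta^2(\vartheta\rho)(w)\,J\,dV+C\int\zeta^2(wR+|\hat H|^2)\,dV.\tag{5.4}$$

We decompose the first integral according to the value of $\hat G$. Choose a compact neighborhood $\mathcal K$ of $I$ in the positive definite matrices, on which $0.9\le\sqrt{\det}\le1.1$. Choose a smooth $\chi\ge0$ supported in its interior with $\int\chi(TT^T)\,dT=1$, where $dT$ is Haar measure on ${\rm GL}(n-2)$. Put
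$$U_T=\{x\in B_{1/2}:T\hat GT^T\in\mathcal K\}.$$
By invariance, at almost every point $\int\chi(T\hat GT^T)\,dT=1$ and $\int1_{U_T}\,dT\le C$. On $U_T$, the weight $\rho(w)$ is comparable to the constant $\rho_T=\rho(|\det T|^{-1})$.

Write $J$ in terms of $Tz$. Then $\chi(T\hat GT^T)(\vartheta\rho)(w)J$ is a finite sum of terms $\rho_T\langle df_1\wedge df_2,\beta\rangle$. Here $f_i=F_i(T\hat GT^T)$, where $F_i$ is a fixed smooth function supported in $\mathcal K$ that agrees with a matrix entry near $\operatorname{supp}\chi$. Moreover,
$$|f_i|+|\beta|\le C\,1_{U_T},\qquad |df_i|+|\nabla\beta|\le CK\,1_{U_T}.$$
The term vanishes unless $U_T\subset\{w\le3/4\}$. We have
$$\zeta^2\langle df_1\wedge df_2,\beta\rangle=\langle df_1\wedge d(\zeta f_2),\zeta\beta\rangle-\zeta f_2\langle df_1\wedge d\zeta,\beta\rangle.$$
Apply (5.2) and Lemma 4.3 to the first term, and Young's inequality to the second. For any $\eta\in(0,1)$,
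$$\Big|\int\zeta^2\langle df_1\wedge df_2,\beta\rangle\,dV\Big|\le C(\sqrt\varepsilon+\eta)\int_{U_T}\zeta^2K^2+\frac C\eta\int_{U_T}|D\zeta|^2.$$
Multiplying by $\rho_T$ and integrating in $T$ bounds the first integral in (5.4) by
$$C(\sqrt\varepsilon+\eta)I_\kappa+C\eta^{-1}\|D\zeta\|_\infty^2\,\big|B_{1/2}\cap\{w\le3/4\}\big|.$$
The last set has measure at most $CE^q$ by (5.1). Fix $\eta$ small and absorb $I_\kappa$. Estimate $\int\zeta^2wR$ by (3.6), and let $\kappa\downarrow0$. ∎

### 5.2 An identity along the level surfaces

Apply Gram–Schmidt to $\nabla u^3,\dots,\nabla u^n,\nabla u^1,\nabla u^2$, obtaining $e_3,\dots,e_n,e_1,e_2$. Put $\theta_i=\langle\nabla_{e_i}e_1,e_2\rangle$, computed pointwise by the chain rule. Thus $\theta_i=H^1(e_2,e_i)$ at a point where $G=I$. Define
$$W=(2\theta_2-t_1)e_1-(2\theta_1+t_2)e_2+\sum\Gamma^a_{\mu\mu}e_a.\tag{5.5}$$
Then $|W|\le C|H|_G$.

The next identity is an averaged Gauss–Bonnet formula for the level surfaces of $z$. For related formulas on smooth manifolds see [Wa, Ste]. The Hessians of $u^1$ and $u^2$ do not occur on its right-hand side.

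**Lemma 5.2.** *For Lipschitz $\zeta$ with compact support in $B_{1/2}$,*
$$\int w\,d\zeta(W)\,dV=\int\zeta w\Big(2\lambda+\sum\Gamma^a_{b\mu}\Gamma^b_{a\mu}-\sum\Gamma^a_{\mu\mu}t_a\Big)dV.\tag{5.6}$$

*Proof.* First let $u$ be any smooth map with $Du$ invertible on $\operatorname{supp}\zeta$. It need not be harmonic. Then $e_\mu,w\in\mathcal A$ near this support, and $\langle\nabla_{e_i}e_\mu,e_a\rangle=-\Gamma^a_{i\mu}$. Hence
$$\operatorname{div}e_1=\theta_2-t_1,\qquad\operatorname{div}e_2=-\theta_1-t_2,\qquad W=\sum_\mu\big(e_\mu\operatorname{div}e_\mu-\nabla_{e_\mu}e_\mu\big).$$
Using $\Gamma^a_{12}=\Gamma^a_{21}$, we also find
$$\sum_\mu\big((\operatorname{div}e_\mu)^2-\operatorname{tr}(\nabla e_\mu\circ\nabla e_\mu)\big)=-2\theta_2t_1+2\theta_1t_2+t_1^2+t_2^2-\sum\Gamma^a_{b\mu}\Gamma^b_{a\mu},$$
$$w^{-1}dw(W)=2\theta_2t_1-2\theta_1t_2-t_1^2-t_2^2+\sum\Gamma^a_{\mu\mu}t_a.$$
Insert $X=e_\mu$ and $Y=\zeta we_\mu$ in (3.1), and sum over $\mu$. The terms with $\theta$ cancel, and (5.6) follows.

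For the given $u$, let $u_s$ be its mollification at scale $s$. Call $x$ *good* if $\operatorname{avg}_B|g-g_B|\le\delta_1$ on $B=B_{2s}(x)$. If $\delta_1$ and $\varepsilon$ are small, then at good points
$$|G_B^{-1/2}Du_s(x)|+\big|(G_B^{-1/2}Du_s(x))^{-1}\big|\le C.\tag{5.7}$$
Otherwise, rescaling gives a sequence of metrics converging in $L^1$ to a constant metric. The normalized harmonic maps converge strongly in $W^{1,2}_{\rm loc}$. Their limit is harmonic with Gram matrix $I$, so it is an affine isometry by (3.3). This proves (5.7).

Let $Z_s$ be the $2s$-neighborhood of the points of $\operatorname{supp}\zeta$ that are not good. Poincaré's inequality and Vitali's lemma give $|Z_s|\le Cs^2\int_{Z_s}|Dg|^2$, and hence $|Z_s|=o(s^2)$. Choose a cutoff $\eta_s$ that vanishes near these points, equals $1$ outside $Z_s$, and satisfies $|D\eta_s|\le C/s$. Formula (5.6) holds for $u_s$ and $\zeta\eta_s$. At good points $|W_s|\le C(s^{-1}+|Dg|)$, so the term containing $d\eta_s$ tends to zero.

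The other integrands converge almost everywhere along a subsequence. To dominate them, let $x$ be good and put $w^B=(\det\hat G_B)^{1/2}$. By (3.4) and Lemma 4.3,
$$G\le CG_B\ \text{ on }B_s(x),\qquad\operatorname{avg}_{B_s(x)}(w^B/w)^{3/2}\le C.$$
The difference $D^2u-H$ is a product of Christoffel symbols and $Du$. Thus (5.7) and Hölder's inequality give, at almost every good point,
$$|W_s|\le C\,\mathcal M(|H|_G+|Dg|),\qquad \sqrt{w_s}\,K_s\le C\Big(\mathcal M\big[(\sqrt wK+|Dg|)^{3/2}\big]\Big)^{2/3}.$$
Here $\mathcal M$ is the maximal operator, applied to restrictions to a neighborhood of $\operatorname{supp}\zeta$. The first majorant is in $L^{q_1}$ by (5.1). The second is in $L^2$ by Lemma 5.1. Dominated convergence finishes the proof. ∎

### 5.3 The defect measure

**Proposition 5.3.** *Let $(g_j,u_j)$ satisfy (A$_{\varepsilon_j}$), with $\varepsilon_j\to0$, $u_j(0)=0$ and $E_j>0$. Use the notation of Lemma 4.1. Along a subsequence, $h_j/E_j\to\gamma\circ\varphi$ in $L^1(B_{1/4})$, where $\|\gamma\|_{W^{1,q}(\Omega)}\le C$. The distribution $P=\frac12\Delta_0\gamma$ is a positive semidefinite measure, and*
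$$\int\psi\,dP^{ik}=\lim\frac1{c_0E_j}\int_{B_{1/4}}\psi(u_j)\langle H_j^i,H_j^k\rangle\,dV_j\qquad(\psi\in C_c^\infty(\Omega)).\tag{5.8}$$
*Write $P=A\sigma$ with $\sigma=\operatorname{tr}P$. Then $\sigma(\Omega)\le C$, and*
$$\boxed{\ \sum_k\partial_kP^{ik}=\tfrac12\partial_i\sigma,\qquad\text{the third largest eigenvalue of }A\text{ is}\ge1/C\quad\sigma\text{-a.e.}\ }$$

*Proof.* We omit the index $j$. Compactness and the bounds follow from (5.1). Testing (3.3) with $\psi(u)$ and using (4.1) gives (5.8), since $|\lambda|\le E^2$.

The function $f=\det Du$ belongs to $\mathcal A$, and $1/f\in L^2(B_{1/2})$ by Lemma 4.3. The gradient of $f/\sqrt{f^2+\kappa}$ is dominated by $|Df|/|f|$, so it tends to zero in $L^1$ as $\kappa\downarrow0$. Hence $f$ has constant sign. It follows that $\int(\partial_i\psi)(u)\sqrt{\det G}\,dV=0$. Subtracting this from the weak form of $\Delta u^i=0$ gives
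$$\int\sum_k\big(G^{ik}-\sqrt{\det G}\,\delta^{ik}\big)(\partial_k\psi)(u)\,dV=0.$$
Divide by $E$ and use $\|h\|_2^2=o(E)$. We obtain
$$\sum_k\partial_k\gamma^{ik}=\tfrac12\partial_i\operatorname{tr}\gamma,\tag{5.9}$$
and hence the equation for $P$.

Let $\gamma_V=\gamma^{11}+\gamma^{22}$ and $\gamma_N=\operatorname{tr}\gamma-\gamma_V$, and define $P_V,P_N$ in the same way. Take $\zeta=\psi(u)$ in Lemma 5.1. We have
$$-\int\langle dw,d\zeta^2\rangle\,dV=\int(w-1)\Delta\zeta^2\,dV,\qquad w-1=\tfrac12\sum_{a\ge3}h^{aa}+O(|h|^2).$$
Therefore
$$\limsup\frac1E\int\psi(u)^2wK^2\,dV\le C\int\psi^2\,dP_N.\tag{5.10}$$

Next we linearize the left side of (5.6). By (3.7), $w\,du^i(W)$ is a linear combination of the functions $\langle dG^{kl},du^p\rangle$, with coefficients smooth in $G>0$. Freezing the coefficients at $G=I$ causes an error at most $C|h||H|_G$, which is $o(E)$ in $L^1$ by (5.1). Integration by parts, using $\Delta u^p=0$, shows that
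$$\frac1{c_0E}\int\psi(u)\langle dG^{kl},du^p\rangle\,dV\to\int\psi\,\partial_p\gamma^{kl}\,dy.$$
Thus the linearization of (5.5) is the field $W_0$ with components
$$W_0^1=2\partial_2\gamma^{12}-\partial_1\gamma^{22}-\tfrac12\partial_1\gamma_N,\qquad W_0^2=-\partial_2\gamma^{11}-\tfrac12\partial_2\gamma_N,$$
$$W_0^a=\partial_1\gamma^{a1}+\partial_2\gamma^{a2}-\tfrac12\partial_a\gamma_V\qquad(a\ge3).$$
Write $\Delta_V=\partial_1^2+\partial_2^2$ and $\Delta_N=\Delta_0-\Delta_V$. By (5.9),
$$\sum_i\partial_iW^i_0=\sum_{\mu\le2}\sum_k\partial_\mu\partial_k\gamma^{\mu k}-\Delta_V\gamma_V-\tfrac12\Delta_V\gamma_N-\tfrac12\Delta_N\gamma_V=-\tfrac12\Delta_0\gamma_V=-P_V.$$

Now (5.6) with $\zeta=\psi(u)^2$, together with (5.10), gives $P_V\le CP_N$. We may rotate $u$ by any fixed orthogonal matrix. Using a countable dense set of rotations, we see that, $\sigma$-almost everywhere, the trace of $A$ on every $(n-2)$-dimensional subspace is at least $1/C$. This proves the eigenvalue bound. ∎

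**Lemma 5.4.** *There is a function $\omega(\tau)\to0$ as $\tau\to0$, depending only on $n$ and $\Lambda$, such that every such limit satisfies*
$$\int_{B_{1/8}}\Big(\operatorname{avg}_{B_\tau(x)}\big|\gamma\circ\varphi-(\gamma\circ\varphi)_{B_\tau(x)}\big|\Big)^3dx\le\omega(\tau)\,\tau^2.$$

*Proof.* Choose $r_0=1/C$ so that $\Omega_0=\varphi(B_{1/8})$ has distance at least $20r_0$ from $\partial\Omega$. Let $\Omega_1$ be the $r_0$-neighborhood of $\Omega_0$. Set $\Theta(y,r)=r^{2-n}\sigma(B_r(y))$. Testing the equation for $P$ with radial vector fields gives the monotonicity formula
$$\Theta(y',r)-\Theta(y',\rho)=2\int_{B_r(y')\setminus B_\rho(y')}\frac{A_y(y-y',y-y')}{|y-y'|^n}\,d\sigma(y).$$
In particular, $\Theta$ is nondecreasing in the radius and bounded by $C$ on all balls used below. By Fubini's theorem,
$$\int_{\Omega_1}I\,d\sigma\le C,\qquad\text{where}\quad I(y)=\int_{B_{2r_0}(y)}\frac{A_y(y-y',y-y')}{|y-y'|^n}\,d\sigma(y').$$

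For $\sigma$-almost every $y$, there is a subspace $L_y$ of dimension $n-3$ with $A_y(\xi,\xi)\ge\operatorname{dist}(\xi,L_y)^2/C$. The part of $B_r(y)$ within distance $\eta r$ of $y+L_y$ is covered by $C\eta^{3-n}$ balls of radius $2\eta r$. Its measure is therefore at most $C\eta r^{n-2}$. Hence
$$\Theta(y,r)\le C\eta+C\eta^{-2}r^{-n}\int_{B_r(y)}A_y(y-y',y-y')\,d\sigma(y').$$
Integrate against $dr/r$ on $(\rho,2r_0)$ and use monotonicity. Then integrate in $y$ and choose $\eta=|\log\rho|^{-1/3}$. This gives
$$\int_{\Omega_1}\Theta(y,\rho)\,d\sigma(y)\le C|\log\rho|^{-1/3}.$$
Since $\Theta^3\le C\Theta^2$, another application of Fubini's theorem yields
$$\int_{\Omega_0}\Theta(y,r)^3\,dy\le Cr^2\int_{\Omega_1}\Theta(y,2r)\,d\sigma(y)\le Cr^2|\log r|^{-1/3}\qquad(r\le r_0).$$

Finally, $\gamma$ is a Newtonian potential of $2P$ plus a harmonic function with bounded $L^1$ norm. By Poincaré's inequality, its mean oscillation on $B_\rho(y)$ is at most
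$$C\rho+C\int_\rho^{r_0}\frac\rho r\,\Theta(y,r)\,\frac{dr}r.$$
By Minkowski's inequality, the $L^3(\Omega_0)$ norm of this expression is at most
$$C\rho+C\rho^{2/3}\int_\rho^{r_0}\Big(\frac\rho r\Big)^{1/3}|\log r|^{-1/9}\,\frac{dr}r=o(\rho^{2/3}).$$
The bi-Lipschitz map $\varphi$ transfers this estimate to $B_{1/8}$. ∎

## 6 Regularity

A point is *regular* if, near it, $g=u^*\tilde g$ for a bi-Lipschitz harmonic map $u\in W^{2,2}$ and a real analytic Einstein metric $\tilde g$. The remaining points form the closed *singular set* $S$.

**Theorem 6.1 (interior regularity).** *There is $\delta_0(n,\Lambda)>0$ with the following property. If a weak Einstein metric satisfies $\operatorname{avg}_B|g-g_B|\le\delta_0$ for all balls in some neighborhood of $x_0$, then $x_0$ is regular. In particular, $S=\emptyset$ if $g$ is continuous, of vanishing mean oscillation, or of class $W^{1,n}$.*

**Theorem 6.2 (size of the singular set).** *For every weak Einstein metric on a closed manifold of dimension $n\ge3$, the set $S$ is empty if $n\le4$. It has Hausdorff dimension at most $n-5$ if $n\ge5$.*

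Both theorems rest on the next statement, which is proved in Sections 6.1 and 6.2.

**Proposition 6.3.** *There is $\delta(n,\Lambda)>0$ such that $x_0$ is regular whenever every ball in some neighborhood of $x_0$ carries a $\delta$-chart.*

### 6.1 Hölder continuity

By Lemma 4.2 and rescaling, we may assume (A$_\varepsilon$) with $\varepsilon$ as small as we wish, and $x_0=0$.

*Step 1: decay of a cubic sum.* There are $\tau<1/100$ and $\varepsilon>0$ such that (A$_\varepsilon$) implies
$$\operatorname{avg}_{x\in B_{1/8}}E(B_\tau(x))^3\le\tfrac14\tau^2E^3.\tag{6.1}$$
This is trivial if $E=0$. For fixed $\tau$, along any convergent sequence as in Proposition 5.3, Lemma 5.4 bounds the upper limit of the left side divided by $E^3$ by $C(\omega(\tau)+\tau)\tau^2$. Choose $\tau$ so that $C(\omega(\tau)+\tau)<1/4$. Then (6.1) follows by contradiction.

Apply (6.1) repeatedly on the smaller balls. After $k$ steps, the centers are averaged against the convolution of the uniform probability measures on $B_{1/8},B_{\tau/8},\dots,B_{\tau^{k-1}/8}$. On $B_{1/16}$ its density equals $|B_{1/8}|^{-1}$. With $E_k(x)=E(B_{\tau^k}(x))$, we obtain
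$$\int_{B_{1/16}}E_k^3\,dx\le C\,4^{-k}\tau^{2k}E^3\qquad(k\ge1).\tag{6.2}$$

*Step 2: a superlinear energy bound.* Since $G$ is bounded, telescoping its means gives $|h|\le CE+C\sum_{k\ge2}E_k$ almost everywhere on $B_{1/32}$.

Let $k\ge2$ and $|x-x'|<\tau^k$. Then $E_k(x)\le CE_{k-1}(x')$. The rescaled estimate (5.1) and the bound $G\le CI$ also give
$$\operatorname{avg}_{B_{\tau^k}(x')}|H|^2\le C\tau^{-2k}E_{k-1}(x').$$
By Fubini's theorem and (6.2),
$$\int_{B_{1/32}}E_k^2|H|^2\le C\tau^{-2k}\int_{B_{1/16}}E_{k-1}^3\le C\,4^{-k}E^3.$$
Cauchy–Schwarz and $\|H\|_2^2\le CE$ now give $\int_{B_{1/32}}|h||H|^2\le CE^2$.

Testing (3.3) with $\zeta^2h$ and using (5.1), we get $\int_{B_{1/64}}|Dh|^2\le CE^q$. By (3.7), $|H|^2\le C|Dh|^2$ where $|h|\le1/2$. Elsewhere, $|H|^2\le2|h||H|^2$. Therefore
$$\int_{B_{1/64}}|H|^2\le CE^q.\tag{6.3}$$

*Step 3: decay at every point.* Since $q>1$, formulas (5.8) and (6.3) show that $P=0$ on $\varphi(B_{1/64})$ for every blow-up. Thus $\gamma$ is harmonic there, and $\gamma\circ\varphi$ oscillates by at most $Ct$ on $B_t$ for small $t$. A second contradiction argument gives $\tau_1\in(0,1)$ such that, for smaller $\varepsilon$,
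$$E(B_{\tau_1})\le\tau_1^{1/2}E.$$
Iteration yields $E(B_r(x))\le C\varepsilon r^{1/2}$ for $x\in B_{1/4}$ and $r\le1/2$. Hence all the means $G_{B_r(x)}$ are within $C\varepsilon$ of $I$. By Campanato's criterion, $G\in C^{0,1/2}(B_{1/4})$.

The lower bound in the definition of a chart, used with $r=2|x-x'|$, now shows that $u$ is bi-Lipschitz on $B_{1/8}$.

### 6.2 Smoothness

In the coordinates $y=u(x)$, the metric $\tilde g$ has inverse $G\circ u^{-1}\in C^{0,1/2}\cap W^{1,2}$. By (3.7), equation (3.3) becomes a uniformly elliptic diagonal system for this matrix. Its coefficients are smooth functions of the unknown, and its right side grows quadratically in the gradient. Continuous weak solutions of such systems are smooth [Gi, Chapter VI].

The coordinate functions are harmonic. Comparing the classical Bochner formula with (3.3) gives $\operatorname{Ric}(\tilde g)=\lambda\tilde g$, and analyticity follows from [DK]. This proves Proposition 6.3. ∎

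*Proof of Theorem 6.1.* On a ball $B$ of radius $r$, let $v$ be harmonic with the boundary values of $l(x)=g_B^{1/2}x$. Then $v-l$ solves an equation whose right side is the divergence of a field bounded by $C|g-g_B|$. The energy estimate and Stampacchia's maximum estimate give
$$\operatorname{avg}_B|D(v-l)|^2\le C\delta_0,\qquad\sup_B|v-l|\le Cr\delta_0^{1/(2n)}.$$
Thus $v$ is a $\delta$-chart if $\delta_0$ is small, and Proposition 6.3 applies. ∎

### 6.3 Metrics of large oscillation

Let $M$ be closed and connected. The distance
$$d(x,y)=\sup\{f(x)-f(y):|df|\le1\text{ a.e.}\}$$
is bi-Lipschitz equivalent to a smooth Riemannian distance.

Lemma 3.1 applies to $f=(1-\Delta)^{-1}\psi$ for smooth $\psi$. Since $|\nabla df|^2\ge(\Delta f)^2/n$, these functions satisfy the Bakry–Émery inequality ${\rm BE}(\lambda,n)$. By density of smooth $\psi$ in $W^{1,2}$, its weak form holds for all $f$ with $\Delta f\in W^{1,2}$. Functions with bounded differential are Lipschitz. Hence $(M,d,dV)$ is an ${\rm RCD}(\lambda,n)$ space whose energy is the Dirichlet integral of $g$, by [AGS, Theorem 1.1] and [EKS, CM]. Since $dV$ is Ahlfors $n$-regular, it is a constant multiple of $\mathcal H^n$ [Ho].

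A *blow-up* is a pointed limit of spaces $(M,d/r_j,x_j)$ with $r_j\to0$. Every blow-up is bi-Lipschitz equivalent to $\mathbb R^n$, and tangent cones of blow-ups are again blow-ups. We use the following facts about noncollapsed RCD spaces.

**(R1)** [DG] Tangent cones are metric cones. The points at which no tangent cone splits off $\mathbb R^{k+1}$ form a set of dimension at most $k$. If a small ball is sufficiently Gromov–Hausdorff close to a Euclidean ball, relative to its radius, then all smaller balls near its center are almost Euclidean in distance and volume.

**(R2)** [BNS, Theorem 3.8] If the rescaled spaces converge to $\mathbb R^k\times Z$, then on balls of any fixed radius there are harmonic $k$-tuples that converge to the projection, with $G\to I$ in $L^1$. Conversely, suppose harmonic $k$-tuples on exhausting balls vanish at the base points and have $G\to I$ in $L^1_{\rm loc}$. Then a subsequence converges to the projection of such a splitting. The gradient and Hessian bounds required in [BNS] follow from (3.4) and (3.5).

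By (R2), almost Euclidean balls carry $\delta$-charts. Proposition 6.3 makes them smooth, and Anderson's curvature estimate [An] then applies. We obtain:

**(R3)** If a blow-up has a Euclidean tangent cone at $y$, then near $y$ the approximating spaces are regular, and they converge smoothly to a Ricci-flat metric. In particular, a point of $M$ with a Euclidean tangent cone is regular.

At $\mathcal H^{n-2}$-almost every point, $r^{2-n}\int_{B_r(x)}|Dg|^2\to0$. The construction in Section 6.2 then gives $\delta_r$-charts on $B_r(x)$ with $\delta_r\to0$. By (R2), such a point has a Euclidean tangent cone. Therefore
$$\mathcal H^{n-2}(S)=0.\tag{6.4}$$

To improve this, we adapt the slicing argument of Cheeger and Naber [CN].

**Lemma 6.4.** *Let $z_j:B_4\to\mathbb R^{n-2}$ be harmonic for weak Einstein metrics $g_j$, with $\lambda_j\to0$ and $G\to I$ in $L^1$. There are sets $Y_j$ with $|Y_j|\to0$ such that $a_{z_j}(B_r(x))\to0$, uniformly for $0<r\le1$ and $x\in B_1\setminus z_j^{-1}(Y_j)$.*

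*Proof.* Let $w_\ell$ be the square root of the Gram determinant of the first $\ell$ components. By (3.5), (3.6) and (2.1),
$$m_j:=\sum_\ell|\Delta w_\ell|(B_2)\to0.$$
Choose $\delta_j\to0$ with $m_j/\delta_j\to0$. Let $s(x)$ be the supremum of the radii $r\le1$ for which
$$|\Delta w_\ell|(B_r(x))>\delta_jr^{-2}\int_{B_r(x)}w_\ell\quad\text{for some }\ell,$$
with $s(x)=0$ if there are none. Then $s\to0$ uniformly on $B_1$.

We claim that $a_{z_j}(B_r(x))\to0$ uniformly for positive $r\in[s(x),1]$. Otherwise, for some small fixed $\varepsilon$, there are points $x_j$ whose largest radius $r_j$ with $a_{z_j}(B_{r_j}(x_j))=\varepsilon$ satisfies $r_j\ge s(x_j)$. Necessarily $r_j\to0$. Rescale this ball to $B_1$, and multiply $z_j$ by a lower triangular matrix so that $G_{B_1}=I$. This multiplies each $w_\ell$ by a constant. Comparing means on successive balls and using (3.4), we get $|G|\le CL^{C\varepsilon}$ on $B_L$ for $1\le L\le1/(2r_j)$. Also, $\Delta w_\ell\to0$ locally in total variation.

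Suppose a sequence of functions has such growth, and its Laplacians tend to zero locally in total variation. On $B_L$, the functions differ by $o(1)$ in $L^1$ from their harmonic replacements. By De Giorgi's estimate, the replacements oscillate by at most $C(\rho/L)^\alpha L^{C\varepsilon}$ on $B_\rho$. For small $\varepsilon$, the sequence is therefore asymptotically constant in $L^1_{\rm loc}$.

This applies to each $w_\ell$. Assume inductively that $H^1,\dots,H^{\ell-1}\to0$ in $L^2_{\rm loc}$. By (3.3), it also applies to $G^{ab}$ for $a<\ell$, so $G^{ab}\to\delta^{ab}$. Then $w_\ell^2-G^{\ell\ell}\to0$, and hence $G^{\ell\ell}\to1$. Now (3.5) gives $H^\ell\to0$. At the end of the induction $G\to I$, contradicting $a_{z_j}(B_1)=\varepsilon$.

Set $Y_j=z_j(\{s>0\})$. Cover $\{s>0\}$ by balls $5B$, where the balls $B=B_r(x)$, $r=s(x)$, are disjoint. By the claim and (3.4), $G\le CG_B$ on $5B$, and $(\det G_B)^{1/2}\le C\operatorname{avg}_Bw_\ell$ for every $\ell$. Thus
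$$|z_j(5B)|\le Cr^{n-2}(\det G_B)^{1/2}\le C\delta_j^{-1}\sum_\ell|\Delta w_\ell|(B).$$
Summing gives $|Y_j|\le Cm_j/\delta_j\to0$. ∎

*Proof of Theorem 6.2.* We prove by induction on $k\le\min(4,n)$ that a blow-up $Y=\mathbb R^{n-k}\times\mathcal C$, with $\mathcal C$ a metric cone, is Euclidean. By (R1) and (R3), this proves the theorem.

For $k=1$, the cone is a line or a half-line. A half-line is excluded because $Y$ is homeomorphic to $\mathbb R^n$. For $k\ge2$, let $o$ be the vertex. By the induction hypothesis and (R3), $Y$ is smooth and Ricci-flat outside $\mathbb R^{n-k}\times\{o\}$, and the convergence is smooth there.

Let $k=2$, and suppose that $\mathcal C$ is not the plane. In the approximating spaces, let $\varrho(x)$ be the supremum of radii $r$ for which the metric ball of radius $r$ about $x$ is regular and has $|{\rm Rm}|\le r^{-2}$. Take harmonic maps $z_j$ converging to the projection onto $\mathbb R^{n-2}$. They are Lipschitz, so $|z_j(S)|=0$ by (6.4). Choose $y_j\to0$ outside $Y_j\cup z_j(S)$. Let $\Sigma_j$ be the intersection of $z_j^{-1}(y_j)$ with a fixed small closed ball about the base point.

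Near each smooth point of $\{0\}\times\mathcal C$, the maps $z_j$ converge smoothly to a submersion. Hence the sets $\Sigma_j$ approach the vertex. Let $p_j$ minimize $\varrho$ on $\Sigma_j$. Then $\varrho(p_j)>0$, $\varrho(p_j)\to0$, and $p_j\to(0,o)$.

Blow up at $p_j$ at scale $\varrho(p_j)$. By Lemma 6.4 and (R2), a subsequential limit is $\mathbb R^{n-2}\times Z$, and the normalized maps $z_j-y_j$ converge to the projection. After passing to a further subsequence, the sets $\Sigma_j$ converge to a nonempty closed subset of $\{0\}\times Z$. In the new scale $\varrho\ge1$ on $\Sigma_j$, so the convergence is smooth near this subset. The submersion argument shows that the subset is also open in $\{0\}\times Z$.

Thus $Z$ is a complete smooth flat surface. It has quadratic area growth, so it is $\mathbb R^2$. By (R3), the rescaled values $\varrho(p_j)$ tend to infinity. They equal $1$, a contradiction.

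For $k=3,4$, the cross-section of $\mathcal C$ is a closed Einstein manifold of dimension two or three, and has constant curvature one. The smooth part considered above is homeomorphic to the complement in $\mathbb R^n$ of a closed $\mathcal H^{n-2}$-null set. Such a complement is simply connected [MRV]. Hence the cross-section is the round sphere, and $Y=\mathbb R^n$. ∎

### 6.4 Remarks on singular examples

The following construction is standard, compare [AS]. Let $g_5$ be one of Böhm's non-round Einstein metrics on $S^5$ [Bö], normalized by $\operatorname{Ric}=4g_5$. For $n\ge6$, consider
$$g=dt^2+\cos^2t\;g_{S^{n-6}}+\sin^2t\;g_5,\qquad0\le t\le\pi/2,$$
on the join $S^{n-6}*S^5=S^n$. It satisfies (1.2) and belongs to $W^{1,p}$ for every $p<6$. It is Einstein outside $\{t=0\}$. That set has zero capacity, so $g$ is a weak Einstein metric. Its curvature is unbounded near $\{t=0\}$, and hence $S=S^{n-6}$.

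Thus the oscillation hypothesis cannot be dropped from Theorem 6.1, and the bound in Theorem 6.2 can be lowered by at most one.

## 7 Conclusion and open problems

Weak Einstein metrics on closed manifolds are smooth in dimensions three and four, and continuous weak Einstein metrics are smooth in every dimension. Square integrability of $Dg$ is used only qualitatively. The thresholds in Theorem 6.1 and Proposition 6.3 do not depend on its norm.

We do not decide whether singular sets of codimension five occur. By the construction in Section 6.4, a non-round positive Einstein metric on $S^4$ would produce them. Theorem 6.2 uses compactness of $M$ only to invoke the global RCD theory, and we have not proved a local version. Boundary regularity also remains to be studied.

## A Appendix

### A.1 Mollification of the Ricci tensor

Let $g_s=g*\rho_s$ be a standard mollification. We show by a Friedrichs commutator argument that
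$$\operatorname{Ric}(g_s)-\lambda g_s\to0\quad\text{in }L^1_{\rm loc}.\tag{A.1}$$
Schematically, $\operatorname{Ric}(g)=a(g)D^2g+b(g)(Dg,Dg)$ with $a,b$ smooth. For $f\in L^2$, the product $a(g)Df$ means $D(a(g)f)-D(a(g))f$. We have
$$a(g_s)D(f*\rho_s)-(a(g)Df)*\rho_s=\int D\rho_s(x-y)\big(a(g_s(x))-a(g(y))\big)f(y)\,dy+\big(D(a(g))f\big)*\rho_s.$$
The right side is bounded in $L^1_{\rm loc}$ by $C\|Dg\|_2\|f\|_2$. The left side tends to zero in $L^1_{\rm loc}$ for smooth $f$, and hence for every $f\in L^2$. Take $f=Dg$. The quadratic terms converge in $L^1_{\rm loc}$, and $\operatorname{Ric}(g)*\rho_s=\lambda g_s$. This proves (A.1).

### A.2 Proof of Lemma 3.1

Once $df\in\mathcal A$ is known, (3.2) follows from (3.1) with $X=\nabla f$ and $Y=\zeta\nabla f$. The error in (A.1) is small only in $L^1$, so we approximate the equation by one whose flux is almost bounded.

After rescaling, we work on a ball $B_4$ compactly contained in the domain, where $f$ is bounded. Constants may now depend on $f,\psi,\kappa,\lambda,g$.

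*The approximate problem.* Take smooth $g_j\to g$ as above, so that $b_j=|\operatorname{Ric}(g_j)-\lambda g_j|\to0$ in $L^1(B_4)$. Put $\beta=1/(2n)$. Choose $t=t_j\in(0,\beta/2)$ so small that $\|b_j\|_{L^{1/(1-2t)}}\to0$.

Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
$$m(0)=0,\qquad m'(s)=\chi(s)+(1-\chi(s))\,t s^{t-1},\qquad M(s)=\int_0^sm.$$
Then $m$ is increasing and concave, and $\min(s,1)\le m(s)\le\min(s,2+s^t)$.

For small $\eta>0$, let $f_j$ minimize
$$\int_{B_4}\Big(M(|df_j|)+\frac\kappa2(f_j-\eta\psi)^2\Big)dV_j$$
with the boundary values of $\eta f$. This is a scalar, nondegenerate problem with $(1+t)$-growth. Its minimizer is locally $C^{2,\alpha}\cap W^{3,2}$ [LU], which suffices below. Write $s=|df_j|$. Truncation and comparison with $\eta f$ give
$$|f_j|\le C,\qquad\int\min(s,s^2)\le C\eta^2,\qquad\int s\le C\eta.\tag{A.2}$$

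The flux $X=m(s)\nabla f_j/s$ satisfies $\operatorname{div}X=\kappa(f_j-\eta\psi)$. We have $\nabla X=\mathsf A\circ\nabla df_j$, where $\mathsf A$ is symmetric and $0<\mathsf A\le(m/s)I$. Hence $\operatorname{tr}(\nabla X\circ\nabla X)\ge0$ and $\nabla_XX=m\mathsf A\nabla s$. The Ricci identity for $g_j$ gives
$$\operatorname{div}(m\mathsf A\nabla s)\ge\operatorname{tr}(\nabla X\circ\nabla X)-C(m+m^2)-b_jm^2.$$
By Hölder's inequality and the choice of $t$, $\int b_jm^2\to0$.

Test with $\zeta^2\Phi(s)$, where $0\le\Phi\le2$ is Lipschitz and $\Phi'>0$ on $\{\Phi>0\}$. Young's inequality yields
$$\int\zeta^2\Big(\Phi'm\langle\mathsf A\nabla s,\nabla s\rangle+\Phi\operatorname{tr}(\nabla X\circ\nabla X)\Big)\le C\int_{\{\Phi>0\}}\Big(\frac{m^2}{s\Phi'}|D\zeta|^2+\zeta^2(m+m^2)\Big)+o(1).\tag{A.3}$$

*The gradient bound.* Take $\Phi=(k^{-\beta}-s^{-\beta})_+$ with $1/2\le k\le3/4$. On $\{s>k\}$, both $m^2/(s\Phi')$ and $m+m^2$ are at most $Cs^{1/n}$. By (A.2) and Hölder's inequality, for $r<r'\le3$,
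$$\int_{B_r\cap\{k<s<1\}}|Ds|^2\le\frac C{(r'-r)^2}\,\big|B_{r'}\cap\{s>k\}\big|^{1-1/n}+o(1).\tag{A.4}$$
Set $Y(k,r)=\limsup_j|B_r\cap\{s>k\}|$. Sobolev's inequality for a cutoff of $(\min(s,1)-k)_+$ gives, for $k<l\le3/4$,
$$(l-k)^2\,Y(l,r)^{1-2/n}\le C(r'-r)^{-2}\,Y(k,r')^{1-1/n}.$$
We have $(1-1/n)/(1-2/n)>1$ and $Y(1/2,3)\le C\eta$. De Giorgi's iteration therefore gives $Y(3/4,2)=0$ for small $\eta$.

Taking $\Phi=2-(1+s)^{-\beta}$ in (A.3) also gives
$$\int_{B_2\cap\{s<1\}}|\nabla df_j|^2\le C.$$

*The limit $j\to\infty$.* Let $\chi_j$ be a fixed smooth function of $s$, equal to $1$ for $s\le3/4$ and to $0$ for $s\ge1$. By (A.4), $\chi_j\to1$ in $W^{1,2}(B_1)$. The forms $\chi_jdf_j$ are bounded in $L^\infty\cap W^{1,2}(B_1)$. Moreover,
$$d(\chi_jf_j)-\chi_jdf_j\to0,\qquad X-\chi_j\nabla f_j\to0\qquad\text{in }L^2(B_1).$$
For the second limit, note that the difference is bounded in $L^4$ and supported in $\{s>3/4\}$. Thus a subsequence of $f_j/\eta$ converges in $L^1(B_1)$ to some $F_\eta\in W^{1,\infty}\cap W^{2,2}(B_1)$ with $\Delta F_\eta=\kappa(F_\eta-\psi)$.

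*The limit $\eta\to0$.* Choose a diagonal sequence of functions $f_j/\eta$, with $j\to\infty$, whose distances from $F_\eta$ tend to zero in $L^1(B_1)$. By (A.2), their gradients are bounded in $L^2$ on $\{s\le1\}$ and tend to zero in $L^1$ on $\{s>1\}$. Every limit therefore lies in $f+W^{1,2}_0(B_4)$.

By minimality and lower semicontinuity, the energy $\int(|dF|^2+\kappa(F-\psi)^2)\,dV$ of such a limit $F$ is at most that of $f$. Hence $F=f$, and $F_\eta\to f$ in $L^1(B_1)$.

The linear equation now bounds $F_\eta$ in $W^{1,2}_{\rm loc}$. Formula (3.2) is valid for $F_\eta$ and gives
$$\Delta|dF_\eta|^2\ge2|\nabla dF_\eta|^2-C(1+|dF_\eta|^2).$$
Moser's estimate and (2.1) bound $dF_\eta$ in $L^\infty_{\rm loc}\cap W^{1,2}_{\rm loc}(B_1)$, uniformly in $\eta$. Therefore $df\in\mathcal A$. ∎
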